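# INTERMEDIATE DECAY OF RETURN PROBABILITIES ON NONAMENABLE GROUPS

Claude

*Autonomous unpublished manuscript*

A random walk on a nonamenable group is found at its starting point with exponentially small probability. What remains after the exponential factor is divided out? On a connected Lie group, Varopoulos showed that the remainder decays either polynomially or like $\exp(-n^{1/3})$. We prove that this alternative fails for discrete subgroups: simple random walks on explicit finitely presented groups of integer matrices have remainders $\exp(-n^{1/4})$, $\exp(-n^{1/5})$, and so on. On the other hand, no discrete group of real matrices has a remainder decaying faster than $\exp(-n^{1/3})$. We also give one finitely generated group on which every exponent in $(0,1)$ occurs.

**1. Introduction.** How likely is a product of $2n$ random generators of a group to equal the identity? Let $\mu$ be a symmetric, finitely supported probability measure whose support generates a group $\Gamma$. Write $\mu^n$ for its convolution powers and $\rho$ for the norm of convolution by $\mu$ on $\ell^2(\Gamma)$. Kesten [16] showed that $\mu^{2n}(e)^{1/2n}\to\rho$. Thus the finer behavior of the walk is contained in
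$$r_n=\rho^{-2n}\mu^{2n}(e)\le 1 .$$
We are concerned with the possible rates of decay of $r_n$.

For connected unimodular Lie groups, with a continuous compactly supported density in place of $\mu$, the answer is due to Varopoulos [21]. There are two cases, determined by the Lie algebra. Either $r_n$ is bounded below by a power of $n$, or $-\log r_n$ has exact order $n^{1/3}$. The same alternative holds for finitely generated amenable discrete subgroups of $GL_N(\mathbb R)$; see [1] and the survey [19]. A gap between polynomial decay and $\exp(-n^{1/3})$ has been conjectured for all finitely generated amenable groups [14].

Less is known for nonamenable discrete groups. On nonelementary hyperbolic groups $r_n$ has order $n^{-3/2}$ [13], and the rapid decay property implies a polynomial lower bound [7]. Cartwright [5, 6] found that two walks on $\mathbb Z^m*\mathbb Z^m$, $m\ge5$, can have different polynomial orders. Saloff-Coste asked whether the range of behaviors can be wider still (see the introduction of [4]), and further polynomial laws appear in [4] and [12]. Stretched exponentials with any exponent in $[\frac13,1)$ occur on amenable groups [3, 18], hence on their products with a free group. We know of no earlier example, on any finitely generated group, with an exponent strictly between $0$ and $\frac13$.

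Here we determine which part of Varopoulos's alternative passes to discrete subgroups of $GL_N(\mathbb R)$. The gap does not, but the bound $\exp(-n^{1/3})$ does. Throughout, $c$ and $C$ are positive constants that may depend on the walk. The notation $a\lesssim b$ stands for $a\le Cb$, and $a\approx b$ stands for $a\lesssim b\lesssim a$.

Let $A$ and $B$ be two copies of $\mathbb Z^m$. Define a homomorphism $\varphi:A*B\to\mathbb Z$ by $\varphi=0$ on $A$ and $\varphi(z)=z_1$ on $B$. Set
$$T=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \Gamma_m=\mathbb Z^2\rtimes(A*B),$$
with multiplication $(v,q)(v',q')=(v+T^{\varphi(q)}v',qq')$. Let $S$ consist of the $4m+4$ standard generators of $\mathbb Z^2$, $A$ and $B$, inverses included.

THEOREM 1.1. *Let $m\ge5$ and let $\mu$ be uniform on $S$. Then as $n\to\infty$,*
$$-\log r_n\approx n^{1/(m-1)} .$$
*Moreover $\rho=1-m/((2m+2)g)$, where $g$ is the Green function at $0$ of simple random walk on $\mathbb Z^m$.*

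The group $\Gamma_m$ is finitely presented. Since $A*B$ is a right-angled Artin group, it embeds in some $GL_k(\mathbb Z)$ [10]. Hence
$$(v,q)\mapsto\left(q,\begin{pmatrix}T^{\varphi(q)}&v\\0&1\end{pmatrix}\right)$$
embeds $\Gamma_m$ in $GL_{k+3}(\mathbb Z)$, and we obtain the following.

COROLLARY 1.2. *Varopoulos's alternative fails for simple random walk on some finitely presented subgroups of $GL_N(\mathbb Z)$.*

THEOREM 1.3. *Let $\Gamma$ be a finitely generated discrete subgroup of $GL_N(\mathbb R)$. For every symmetric, finitely supported probability measure generating $\Gamma$,*
$$r_n\ge\exp(-Cn^{1/3}),\qquad n\ge1 .$$

Outside the class of discrete matrix groups there is no restriction on the exponent. Now let $A=\mathbb Z^7$, let $B$ be the free group of rank two, and let $\varphi:A*B\to B$ be the retraction that kills $A$. Put a lamp with values in $\mathbb Z/2\mathbb Z$ at each point of $B$ and form
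$$\Delta=\Big(\bigoplus_B\mathbb Z/2\mathbb Z\Big)\rtimes(A*B),$$
where $q$ translates the lamps by $\varphi(q)$. Let $\nu$ be uniform on the lamp group at $e$, and let $\mu_A,\mu_B$ be the simple random walks on $A$ and $B$. The measures
$$\mu_p=\nu*(p\mu_A+(1-p)\mu_B)*\nu,\qquad 0<p<1,$$
all have the same support, and it generates $\Delta$.

THEOREM 1.4. *For each $\alpha\in(0,1)$ there is $p\in(0,1)$ such that the walk $\mu_p$ satisfies, for every $\alpha'<\alpha$ and all large $n$,*
$$\exp(-Cn^{\alpha})\le r_n\le\exp(-n^{\alpha'}).$$

REMARK 1.5. The exponent in Theorem 1.3 is attained by a product walk on $(\mathbb Z^2\rtimes_T\mathbb Z)\times F_2$, so it is optimal among nonamenable groups too. Our examples say nothing about the conjectured gap for amenable groups, and we do not claim that intermediate exponents occur on lattices.

Here is the heuristic behind Theorem 1.1. A long closed path in $\mathbb Z^m*\mathbb Z^m$ follows one coset and makes about $n$ side excursions, each reaching distance $R$ with probability about $R^{2-m}$. Forbidding such excursions costs $\exp(-nR^{2-m})$, after which closing the $\mathbb Z^2$ coordinate costs $\exp(-R)$. Balancing two such costs goes back to Donsker and Varadhan [11]; see [18] for wreath products and [2] for lamps on a tree. The difference here is that confinement is much cheaper than the diffusive $\exp(-nR^{-2})$.

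Section 2 contains an identity for free products and a general lower bound. Theorems 1.1, 1.3 and 1.4 are proved in Sections 3, 4 and 5. Four estimates on the lattice, the torus and the tree are left to the Appendix.

**2. Free products.** By a *weight* on a group we mean a symmetric, finitely supported function $w\ge0$. It acts on functions by $wf(x)=\sum_sw(s)f(xs)$. We will use repeatedly that the norm of a symmetric operator with nonnegative entries is the supremum of its quadratic form on unit vectors.

Let $A$ and $B$ be groups with weights $u_A$ and $u_B$ of norm at most $1$, where $u_A$ is a probability measure. Assume the Green functions $G_i=\sum_{n\ge0}u_i^n$ are positive and square summable. For $i\in\{A,B\}$ write
$$g_i=G_i(e),\qquad F_i=G_i/g_i,\qquad b_i=\sum_{z\ne e}F_i(z)^2,\qquad E_i(f)=\langle f,f-u_if\rangle .$$
Then $E_i\ge0$ and
$$F_i-u_iF_i=\delta_e/g_i .\tag{2.1}$$
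On $Q=A*B$ define
$$w=\lambda_Au_A+\lambda_Bu_B,\qquad \lambda_i=g_i/g_*,\qquad g_*=g_A+g_B-1,$$
and put $\mathcal E(f)=\langle f,f-wf\rangle$. Note that $\lambda_A+\lambda_B=1+1/g_*$.

Each $q\in Q$ is a unique product $z_1\cdots z_k$ of *syllables*, that is, nontrivial elements taken alternately from the two factors. Set $H(q)=F(z_1)\cdots F(z_k)$, where $F$ is $F_A$ or $F_B$ as appropriate, and $H(e)=1$. The choice of $w$ and the product $H$ come from the classical description of Green functions on free products ([22], Section 9).

The *type* $i(q)$ is the factor that does not contain the last syllable of $q$, with $i(e)=B$. As $q$ runs over $Q$, the sets $q\,i(q)$ list every left coset of $A$ and of $B$ exactly once, except for the coset $A$ itself. For $f\in\ell^2(Q)$ define
$$f_q(z)=f(qz)-f(q)F(z),\qquad z\in i(q).$$

LEMMA 2.1. *For $f\in\ell^2(Q)$,*
$$\mathcal E(f)=\lambda_AE_A(f|_A)+\sum_{q\in Q}\lambda_{i(q)}E_{i(q)}(f_q).$$

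PROOF. Every point lies in one coset of each factor. Hence the sum of $\lambda_iE_i$ over the restrictions of $f$ to all cosets is
$$(\lambda_A+\lambda_B)\|f\|^2-\langle f,wf\rangle=\mathcal E(f)+\|f\|^2/g_* .$$
By (2.1), the coset $q\,i(q)$ contributes $\lambda_{i(q)}E_{i(q)}(f_q)+f(q)^2/g_*$. Sum over $q$ and add the contribution of $A$. □

Let $X$ consist of $e$ and the words whose first syllable is in $B$. Every element of $Q$ is uniquely $ax$ with $a\in A$ and $x\in X$. Define $h(ax)=H(x)$. If $b_Ab_B<1$, then summing according to the number of syllables gives
$$\sum_{x\in X}H(x)^2<\infty .\tag{2.2}$$

LEMMA 2.2. *We have $wh=h$.*

PROOF. The function $h$ is constant on $A$, and $h(qz)=h(q)F(z)$ for $z\in i(q)$. By (2.1), $u_ih(q)=(1-1/g_i)h(q)$ when $i=i(q)$, and $u_ih(q)=h(q)$ for the other factor. Thus $wh(q)=(\lambda_A+\lambda_B-1/g_*)h(q)=h(q)$. □

The next lemma combines two standard tools, a trace bound (compare [9]) and the ground state transform.

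LEMMA 2.3. *Let $W$ be a weight on any group.*

(a) *Suppose $f\ne0$ is finitely supported and $\langle f,Wf\rangle\ge(1-\varepsilon)\|f\|^2$, where $0\le\varepsilon\le\frac12$. Then $\|W\|\ge1-\varepsilon$ and*
$$W^{2n}(e)\ge e^{-4n\varepsilon}/|\operatorname{supp}f| .$$

(b) *Suppose $h>0$ and $Wh=h$. Then $\|W\|\le1$, and for $f=h\chi$ with $\chi$ finitely supported,*
$$\|f\|^2-\langle f,Wf\rangle\le\sum_\gamma\sum_{s\in\operatorname{supp}W}\min\{h(\gamma),h(\gamma s)\}^2(\chi(\gamma)-\chi(\gamma s))^2 .\tag{2.3}$$

PROOF. The restriction of $W$ to $\operatorname{supp}f$ is a symmetric matrix with an eigenvalue at least $1-\varepsilon\ge e^{-2\varepsilon}$. The trace of its $2n$th power is at most $|\operatorname{supp}f|\,W^{2n}(e)$. This proves (a).

If $Wh=h$, the left side of (2.3) equals
$$\tfrac12\sum_{\gamma,s}W(s)h(\gamma)h(\gamma s)(\chi(\gamma)-\chi(\gamma s))^2 .$$
This is nonnegative, so $\|W\|\le1$. Also $W(s)h(\gamma s)\le h(\gamma)$ and $W(s)h(\gamma)\le h(\gamma s)$, which gives (2.3). □

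**3. Proof of Theorem 1.1.** Take $u_A$ and $u_B$ to be simple random walk on $\mathbb Z^m$, and drop the subscripts on $G,F,g,b,E$. We use the inequality
$$\sum_zG(z)^2<2G(0)^2,\qquad m\ge5,$$
which says that $b<1$. This is the inequality behind Cartwright's example ([5]; see [22], Section 17.B, where it reads $\Psi>\frac12$). It also follows from the value $\sum_z G(z)^2=1.93\ldots$ for $m=5$ [15]. Indeed $G(0)>1$, and $\sum_z G(z)^2=\int(1-\hat u)^{-2}$ is nonincreasing in $m$ by Jensen's inequality.

The indicator function of the $4m$ generators of $Q$ is $\Lambda_0w$, where $\Lambda_0=4m-2m/g$. Put
$$\Lambda=\Lambda_0+4,\qquad W=\Lambda^{-1}1_S,\qquad h(v,q)=h(q).$$
By Lemma 2.2, $Wh=h$ on $\Gamma_m$. We will see that $\|W\|=1$. This gives $\rho=\Lambda/(4m+4)$, which is the stated value, and $r_n=W^{2n}(e)$.

For an integer $R\ge1$, call $J\subseteq\mathbb Z$ *$R$-dense* if it meets every set of $R$ consecutive integers. The upper bound rests on the following inequality.

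THEOREM 3.1. *Uniformly in $R$, in $R$-dense sets $J$ and in $f\in\ell^2(Q)$,*
$$R^{2-m}\|f\|^2\lesssim\mathcal E(f)+\sum_{\varphi(q)\in J}f(q)^2 .$$

PROOF. For each $q$ of type $B$, apply Lemma A.2 to the function $z\mapsto f(qz)$ and the set $J-\varphi(q)$. The cosets $qB$ partition $Q$. Add the resulting inequalities and use Lemma 2.1. □

*The lower bound.* Write $|x|$ for word length. A word with $k$ syllables and length at least $R$ has a syllable of length at least $R/k$. So by (A.1),
$$\sum_{x\in X,\ |x|\ge R}H(x)^2\lesssim\sum_{k\ge1}kb^{k-1}(R/k)^{4-m}\lesssim R^{4-m}.\tag{3.1}$$
Let $L=18^R$ and
$$\chi(v,ax)=1\{|v|_\infty\le L,\ |a|_\infty\le L\}\,\min\{1,(2-|x|/R)_+\}.$$
Then $|\operatorname{supp}\chi|\le e^{CR}$, and the terms with $x=e$ show that $\|h\chi\|^2\ge L^{m+2}$.

Right multiplication by a generator has one of two effects. It may fix $(v,a)$ and replace $x$ by a neighbor in $X$. By (3.1), these steps contribute at most $CL^{m+2}R^{-2}R^{4-m}$ to the right side of (2.3).

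Otherwise it fixes $x$ and translates $(v,a)$. Only words with $|x|\le2R$ matter, and for these the translation has sup norm at most $3^{|\varphi(x)|}\le9^R$. By (2.2), these steps contribute at most $C9^RL^{m+1}=C2^{-R}L^{m+2}$.

Thus for large $R$, Lemma 2.3(a) applies to $f=h\chi$ with $\varepsilon=CR^{2-m}$. Letting $R\to\infty$ shows $\|W\|=1$, and
$$r_n\ge\exp(-CR-CnR^{2-m}).\tag{3.2}$$

*The upper bound.* For $\theta\in\mathbb R^2/\mathbb Z^2$ set
$$V(\theta)=2\cos2\pi\theta_1+2\cos2\pi\theta_2,$$
and let $V_\theta$ be multiplication by $V(T^{\varphi(q)}\theta)$ on $\ell^2(Q)$. We count the words of length $2n$ in $S$ that equal the identity, detecting the condition $v=0$ by $\int e^{2\pi i\theta\cdot v}d\theta$. Since $T$ is symmetric, this gives
$$\Lambda^{2n}r_n=\int\langle\delta_e,(\Lambda_0w+V_\theta)^{2n}\delta_e\rangle\,d\theta .\tag{3.3}$$
Define
$$J_\theta=\{j\in\mathbb Z:\ |j|>n\ \text{ or }\ |V(T^j\theta)|\le\tfrac{15}4\},\qquad K_\theta=\Lambda_0w+4-\tfrac14\,1\{\varphi\in J_\theta\}.$$
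A closed path of length $2n$ from $e$ stays in $\{|\varphi|\le n\}$. Expanding over paths, we see that the integrand in (3.3) is at most $\langle\delta_e,K_\theta^{2n}\delta_e\rangle\le\|K_\theta\|^{2n}$.

The operator $K_\theta$ has nonnegative entries, and
$$\Lambda\|f\|^2-\langle f,K_\theta f\rangle=\Lambda_0\mathcal E(f)+\tfrac14\sum_{\varphi(q)\in J_\theta}f(q)^2 .$$
Hence $\|K_\theta\|\le\Lambda$ for all $\theta$. If $J_\theta$ is $R$-dense, Theorem 3.1 improves this to $\|K_\theta\|\le\Lambda(1-cR^{2-m})$.

If $J_\theta$ is not $R$-dense, it misses $R$ consecutive integers in $[-n,n]$. Since $T$ preserves Lebesgue measure, Lemma A.3 shows that the set of such $\theta$ has measure at most $Cn2^{-R}$. Therefore
$$r_n\le Cn2^{-R}+\exp(-cnR^{2-m}).\tag{3.4}$$
Take $R=\lceil n^{1/(m-1)}\rceil$ in (3.2) and (3.4) to finish the proof. □

**4. Proof of Theorem 1.3.** It is enough to prove the next theorem. Indeed, Lemma 2.3(a) with $W=\mu/\rho$ then gives $r_n\ge\exp(-CR-CnR^{-2})$ for large $R$, and we take $R\approx n^{1/3}$.

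THEOREM 4.1. *For each $R\ge1$ there is a function $f\ne0$ on $\Gamma$ such that*
$$|\operatorname{supp}f|\le e^{CR},\qquad\langle f,\mu f\rangle\ge\rho(1-CR^{-2})\|f\|^2 .$$

This is a quantitative form of operator norm localization [8]; a localization lemma for cocompact lattices also appears in [23]. The cutoff we use is modeled on the Følner sets of solvable Lie groups, as in [9] and [20].

PROOF. Let $P$ be the group of upper triangular matrices with positive diagonal. Write $y\in P$ as $y=ud$, with $u$ unipotent and $d=\operatorname{diag}(e^{t_1},\dots,e^{t_N})$. Lebesgue measure in the coordinates
$$t_i/R,\qquad u_{ij}e^{-3R(j-i)}\quad(i<j)\tag{4.1}$$
is right invariant. Let $\Phi\ge0$ be a fixed Lipschitz function of these coordinates, supported in the cube where all of them lie in $[-1,1]$, with $\|\Phi\|_2=1$.

Let $y'=u'd'$ range over a fixed compact symmetric subset of $P$. Then $yy'=(uu'')(dd')$, where $u''=du'd^{-1}$. If $y$ is in the cube, the entries of $u''$ are $O(e^{2R})$, and so
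$$|(uu'')_{ij}-u_{ij}|=\Big|\sum_{i\le k<j}u_{ik}u''_{kj}\Big|\lesssim e^{3R(j-i)}e^{-R}.$$
Thus passing from $y$ to $yy'$ changes the coordinates (4.1) by $O(1/R)$. By symmetry the same holds if $yy'$ is in the cube. It follows that
$$\|\Phi(\cdot\,y')-\Phi\|_2\lesssim1/R .\tag{4.2}$$

Factor each invertible matrix as $\gamma=p(\gamma)k(\gamma)$, with $p(\gamma)\in P$ and $k(\gamma)$ orthogonal. For $\gamma\in\Gamma$ let $\xi_\gamma(y)=\Phi(yp(\gamma))$, a unit vector in $L^2(P)$. We have $p(\gamma s)=p(\gamma)p(k(\gamma)s)$, and for $s\in\operatorname{supp}\mu$ the last factor stays in a compact set. So (4.2) gives
$$\langle\xi_\gamma,\xi_{\gamma s}\rangle=1-\tfrac12\|\xi_\gamma-\xi_{\gamma s}\|_2^2\ge1-CR^{-2}.$$
Choose a finitely supported $f\ge0$ with $\|f\|=1$ and $\langle f,\mu f\rangle\ge\rho(1-R^{-2})$. Put $f^y(\gamma)=f(\gamma)\xi_\gamma(y)$. Then
$$\int_P\|f^y\|^2dy=1,\qquad\int_P\langle f^y,\mu f^y\rangle\,dy\ge\rho(1-CR^{-2}).$$
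Hence some $f^y\ne0$ satisfies the required inequality.

It remains to bound its support. If $\gamma,\gamma'\in\operatorname{supp}f^y$, then
$$\gamma^{-1}\gamma'=k(\gamma)^{-1}(yp(\gamma))^{-1}(yp(\gamma'))k(\gamma')$$
has norm at most $e^{CR}$. After a left translation, the support therefore consists of elements of $\Gamma$ with $\|\gamma^{\pm1}\|\le e^{CR}$. Since $\Gamma$ is discrete, two distinct such elements satisfy
$$\|\gamma-\gamma'\|\ge\|I-\gamma^{-1}\gamma'\|/\|\gamma^{-1}\|\ge ce^{-CR}.$$
Comparing volumes in $\mathbb R^{N^2}$ shows that there are at most $e^{C'R}$ of them. □

**5. Proof of Theorem 1.4.** Now $A=\mathbb Z^7$ and $B$ is free of rank two. Take $u_A=\mu_A$ and write $b=b_A$. For $0<t<3^{-1/2}$ take
$$u_B=\frac{4t}{1+3t^2}\,\mu_B .$$
Since $\|\mu_B\|=\sqrt3/2$ [16], we have $\|u_B\|<1$. The function $t^{|y|}$ is square summable, and $1-u_B$ maps it to a positive multiple of $\delta_e$. Hence $F_B(y)=t^{|y|}$. With $\tau=t^2$ we get $b_B=4\tau/(1-3\tau)$, so $b_Ab_B<1$ exactly when $\tau<1/(3+4b)$.

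Let $\zeta=3^{-1/\alpha}$. By Lemma A.4 we can fix such a $\tau$ for which
$$U(y):=\sum_{x\in X,\ \varphi(x)=y}H(x)^2\approx\zeta^{|y|},\qquad y\in B .\tag{5.1}$$
The weight $W=\nu*w*\nu$ is a multiple of $\mu_p$ for some $p\in(0,1)$. This is our choice of $p$. The next theorem takes the place of Theorem 3.1. We first deduce Theorem 1.4 from it.

THEOREM 5.1. *Let $0<\beta<1$. There is $c>0$ with the following property. If $R\ge1$ is an integer, $D\subseteq B$ has at most $3^R$ points, and $f\in\ell^2(Q)$ vanishes outside $\varphi^{-1}(D)$, then*
$$\mathcal E(f)\ge c\,(3\zeta)^{(2-\beta)R}\|f\|^2 .$$

*The lower bound.* The sums $\sum_{z\ne e}F_i(z)^{2-\kappa}$ are finite for small $\kappa>0$ and tend to $b_i$ as $\kappa\to0$. So we can fix $\kappa>0$ with $\sum_XH^{2-\kappa}<\infty$. Let
$$X_R=\{x\in X:\ |\varphi(x)|\le R,\ H(x)\ge\zeta^{R/\kappa}\}.$$
By (2.2), (5.1) and the choice of $\kappa$,
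$$|X_R|\le e^{CR},\qquad\sum_{x\in X\setminus X_R}H(x)^2\lesssim(3\zeta)^R+\zeta^R\lesssim(3\zeta)^R .$$

Put $L=\lceil\zeta^{-R}\rceil$. Let $\chi$ be the indicator of the set of $(\omega,ax)\in\Delta$ such that $x\in X_R$, $|a|_\infty\le L$, and the lamp configuration $\omega$ vanishes outside the ball of radius $R$. Then $\log|\operatorname{supp}\chi|\lesssim3^R$. Extend $h$ to $\Delta$ by ignoring the lamps, so that $Wh=h$.

A step that takes $q$ to $qs$ changes lamps only at $\varphi(q)$ and $\varphi(qs)$. It can therefore leave $\operatorname{supp}\chi$ only if $x$ leaves $X_R$, or if $x=e$ and $a$ leaves its box. For each permitted $\omega$, such steps and their reversals contribute at most $C(L^7(3\zeta)^R+L^6)$ to the right side of (2.3). Each permitted $\omega$ contributes at least $L^7$ to $\|h\chi\|^2$.

Hence Lemma 2.3(a) applies with $\varepsilon=C(3\zeta)^R$ for large $R$. We conclude that $\|W\|=1$ and
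$$r_n=W^{2n}(e)\ge\exp(-C3^R-Cn(3\zeta)^R).$$
For $R=\lceil\alpha\log_3n\rceil$ we have $\zeta^R\le1/n$, so $r_n\ge\exp(-Cn^\alpha)$.

*The upper bound.* Given the projected path $e=q_0,\dots,q_{2n}=e$ in $Q$, the lamps on $D=\{\varphi(q_j):0\le j\le 2n\}$ are independent and uniform. Thus $r_n$ is the sum over closed paths of their $w$-weight times $2^{-|D|}$. Since $\|w\|\le1$, the paths with $|D|>3^R$ contribute at most $2^{-3^R}$.

The set $D$ is a subtree containing $e$, and can be traced in $2(|D|-1)$ steps. So there are at most $16^{3^R}$ possibilities with $|D|\le3^R$. For each of them, Theorem 5.1 bounds the norm of $w$ restricted to $\varphi^{-1}(D)$. This gives
$$r_n\le2^{-3^R}+16^{3^R}\exp\big(-cn(3\zeta)^{(2-\beta)R}\big).$$
Let $0<\alpha'<\alpha$ and $R=\lfloor\alpha'\log_3n\rfloor$. Then
$$n(3\zeta)^{(2-\beta)R}\ge n^{1+(2-\beta)(\alpha'-\alpha'/\alpha)} .$$
As $\beta\uparrow1$, the last exponent tends to $\alpha'+1-\alpha'/\alpha>\alpha'$. Taking $\beta$ close to $1$ yields $r_n\le\exp(-cn^{\alpha'})$ for large $n$. Since $\alpha'<\alpha$ is arbitrary, Theorem 1.4 follows.

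PROOF OF THEOREM 5.1. Call the points $qz$, $z\in i(q)\setminus\{e\}$, the *children* of $q$. They have the opposite type to $q$, and distinct points have disjoint sets of children. Sums over $z$ below range over $i(q)\setminus\{e\}$. Define
$$M(q)=\sum_{q'}H(q^{-1}q')^2\,1\{\varphi(q')\notin D\},$$
where $q'$ runs over $q$ and all its descendants. Then
$$M(q)=1\{\varphi(q)\notin D\}+\sum_zF(z)^2M(qz).\tag{5.2}$$

If $q$ has type $B$, then $M(q)$ is the sum of $U(y)$ over all $y$ with $\varphi(q)y\notin D$. The sphere of radius $R$ has $4\cdot3^{R-1}$ points, so at least $3^{R-1}$ of them occur in this sum. If $q$ has type $A$, all its children have type $B$ and the same image under $\varphi$, so $M(qz)$ does not depend on $z$. By (5.1) and (5.2), in both cases
$$(3\zeta)^R\lesssim M(q)\lesssim1 .\tag{5.3}$$

Multiply (5.2) by $f(q)$. The indicator term vanishes, and $F(z)f(q)=f(qz)-f_q(z)$. Hence
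$$f(q)M(q)=\sum_zF(z)M(qz)f(qz)-d(q),\qquad d(q)=\sum_zF(z)M(qz)f_q(z).\tag{5.4}$$
We claim that
$$d(q)^2\lesssim M(q)E_{i(q)}(f_q).\tag{5.5}$$
For type $B$, the Cauchy–Schwarz inequality, (5.2) and (5.3) give $d(q)^2\lesssim M(q)\|f_q\|^2$. Moreover $\|f_q\|^2\lesssim E_B(f_q)$, because $\|u_B\|<1$. For type $A$ we have $d(q)=M(qz)\langle F_A,f_q\rangle$ for any child $qz$, since $f_q(e)=0$. Here $M(qz)^2\lesssim M(q)$, and Lemma A.1 gives $\langle F_A,f_q\rangle^2\lesssim E_A(f_q)$. This proves (5.5).

Set $\psi=|f|M^{1-\beta/2}$, which lies in $\ell^2(Q)$. By Hölder's inequality and (5.2),
$$\sum_zF(z)^2M(qz)^\beta\le b_{i(q)}^{1-\beta}M(q)^\beta .$$
Apply the Cauchy–Schwarz inequality to the first sum in (5.4) and divide by $M(q)^{\beta/2}$. Using (5.5) and $M\lesssim1$, we get
$$\psi(q)\le b_{i(q)}^{(1-\beta)/2}\Big(\sum_z\psi(qz)^2\Big)^{1/2}+CE_{i(q)}(f_q)^{1/2}.$$
Let $\psi_A$ and $\psi_B$ be the $\ell^2$ norms of $\psi$ on the points of type $A$ and type $B$. Minkowski's inequality and Lemma 2.1 give
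$$\psi_A\le b_A^{(1-\beta)/2}\psi_B+C\mathcal E(f)^{1/2},\qquad\psi_B\le b_B^{(1-\beta)/2}\psi_A+C\mathcal E(f)^{1/2}.$$
Since $b_Ab_B<1$, it follows that $\|\psi\|^2\lesssim\mathcal E(f)$. The lower bound in (5.3) completes the proof. □

## APPENDIX

Let $u$ be simple random walk on $\mathbb Z^m$, $m\ge5$, with $G,F,E$ as in Section 2. Then $2mE(\eta)$ is the sum of the squared increments of $\eta$ over all edges. By [17], Theorem 1.5.4,
$$G(z)\approx(1+|z|)^{2-m},\qquad\text{and so}\qquad\sum_{|z|\ge r}F(z)^2\lesssim r^{4-m}\quad(r>0).\tag{A.1}$$

LEMMA A.1. *Let $\eta\in\ell^2(\mathbb Z^m)$. For every finite set $\Pi\subseteq\mathbb Z^m$,*
$$\sum_{z\in\Pi}\eta(z)^2\le E(\eta)\max_{z\in\Pi}\sum_{z'\in\Pi}G(z-z').$$
*If $m\ge7$, then also $\langle F,\eta\rangle^2\lesssim E(\eta)$.*

PROOF. By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$\langle\xi,\eta\rangle^2\le E(\eta)\int\frac{|\hat\xi|^2}{1-\hat u},\qquad \xi\in\ell^2(\mathbb Z^m).$$
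For $\xi=\eta1_\Pi$ the integral is $\sum_{z,z'}\xi(z)\xi(z')G(z-z')$, which is at most $\|\xi\|^2$ times the stated maximum. This proves the first claim. For $\xi=F$ the integral is $G(0)^{-2}\int(1-\hat u)^{-3}$, which is finite when $m\ge7$. □

LEMMA A.2. *Let $J$ be $R$-dense, let $f\in\ell^2(\mathbb Z^m)$, and put*
$$\eta=f-f(0)F,\qquad I=E(\eta)+\sum_{z_1\in J}f(z)^2 .$$
*Then $\|f\|^2\le CR^{m-2}I$, where $C$ depends only on $m$.*

PROOF. Choose $j\in J$ with $R\le j<2R$, and let $\Pi=\{z:z_1=j,\ |z|_\infty\le2R\}$. By (A.1),
$$\sum_{z\in\Pi}F(z)^2\approx R^{3-m},\qquad\max_{z\in\Pi}\sum_{z'\in\Pi}G(z-z')\lesssim R .$$
Square the identity $f(0)F=f-\eta$, sum over $\Pi$ and use Lemma A.1. The result is $f(0)^2R^{3-m}\lesssim RI$, that is,
$$f(0)^2\lesssim R^{m-2}I .\tag{A.2}$$

The set $J'=J\setminus(-R,R)$ is $4R$-dense. From any $z$, move in the positive first coordinate direction to the first point $z^*$ with $z_1^*\in J'$. Then $\eta(z)^2$ is at most $2\eta(z^*)^2$ plus $8R$ times the sum of the squared increments of $\eta$ along the way. Each point $z^*$ and each edge is used for at most $4R$ values of $z$. Hence
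$$\|\eta\|^2\lesssim R\sum_{z_1\in J'}\eta(z)^2+R^2E(\eta).$$
By (A.1), the sum on the right is at most $2I+Cf(0)^2R^{4-m}$. Since $m\ge5$, we obtain $\|\eta\|^2\lesssim R^2I+f(0)^2$. Finally $\|f\|^2\le2\|\eta\|^2+2f(0)^2\|F\|^2$, and (A.2) gives the result. □

LEMMA A.3. *The set of $\theta\in\mathbb R^2/\mathbb Z^2$ such that $|V(T^j\theta)|>\frac{15}4$ for all $0\le j<R$ has measure at most $C2^{-R}$.*

PROOF. We may assume $R\ge2$. Distances are taken in the sup norm, which $T$ expands by a factor of at most $3$. If $|V(\theta)|>\frac{15}4$, both cosines have the same sign and modulus greater than $\frac78$. So $\theta$ is within $\frac1{10}$ of $(0,0)$ or of $(\frac12,\frac12)$. In the second case $T\theta$ is within $\frac3{10}$ of $(\frac12,0)$, and therefore $|V(T\theta)|\le\frac{15}4$.

Thus for $\theta$ in our set and $0\le j\le R-2$, the point $T^j\theta$ has a lift $\theta^{(j)}\in[-\frac1{10},\frac1{10}]^2$. For $j<R-2$, the integer vector $T\theta^{(j)}-\theta^{(j+1)}$ has norm at most $\frac4{10}$, so it vanishes. Hence $|T^{R-2}\theta^{(0)}|_\infty\le\frac1{10}$. The larger eigenvalue of $T$ exceeds $2$, so $\theta^{(0)}$ lies in a fixed strip of width $C2^{-R}$. □

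LEMMA A.4. *In the setting of Section 5, for each $\zeta\in(0,\frac13)$ there is $\tau\in(0,1/(3+4b))$ for which (5.1) holds.*

PROOF. Let $\tau<1/(3+4b)$. Put $\sigma(y)=\tau^{|y|}1\{y\ne e\}$ and $Y=\sum_{j\ge0}b^j\sigma^{*j}$. Since $b\,b_B<1$, the function $Y$ is summable. It is positive and radial; write $Y_k$ for its value at distance $k$ from $e$.

A word of $X$ with $j\ge1$ syllables from $B$ has either $j-1$ or $j$ syllables from $A$. Therefore
$$U=\delta_e+(1+b)\sum_{j\ge1}b^{j-1}\sigma^{*j}=\delta_e+\frac{1+b}{b}\,(Y-\delta_e).$$
Set $Z=(1+3\tau^2)\delta_e-4\tau\mu_B$. A direct computation gives $Z*(\delta_e+\sigma)=(1-\tau^2)\delta_e$. Convolving the identity $Y-b\sigma*Y=\delta_e$ with $Z$, we find
$$(1+b)Z*Y-b(1-\tau^2)Y=Z .$$
At distance $k\ge2$ this reads
$$Y_{k-1}+3Y_{k+1}=a(\tau)Y_k,\qquad a(\tau)=\frac{1+(3+4b)\tau^2}{(1+b)\tau}.$$
The function $a$ is continuous, tends to $\infty$ at $0$, and equals $4$ at $1/(3+4b)$. Since $\zeta^{-1}+3\zeta>4$, we can choose $\tau$ in the required interval with $a(\tau)=\zeta^{-1}+3\zeta$. The characteristic roots of the recurrence are then $\zeta$ and $1/(3\zeta)>1$. As $Y$ is bounded, $Y_k=Y_1\zeta^{k-1}$ for $k\ge1$, and (5.1) follows. □
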